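\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand\sE{{\mathcal E}}
\newcommand\sG{{\mathcal G}}
\newcommand\sJ{{\mathcal J}}
\newcommand\sM{{\mathcal M}}
\newcommand\sO{{\mathcal O}}
\newcommand\sW{{\mathcal W}}
\newcommand\bC{{\mathbb C}}
\newcommand\fm{{\mathfrak m}}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\at}{at}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
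\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Tangent sheaves of finite projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Herzog and Vasconcelos predicts that, in characteristic zero, a module of
derivations of finite projective dimension is free. We prove it for all positively graded
algebras and for all local complete intersections, and show that in both cases the ring is
regular. For an arbitrary variety we show that, at the generic point of a component of codimension
$c$ of the singular locus, the projective dimension can only be $c-2$ or infinite, and that in
the first case the local ring is Gorenstein.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex algebraic variety. By the Jacobian criterion, $X$ is smooth exactly when
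$\Omega^1_X$ is locally free. The Zariski--Lipman problem \cite{Li65} asks whether the tangent sheaf
$T_X$ detects smoothness as well. It does so for spectra of positively graded algebras, by Hochster
\cite{Ho77}; for hypersurfaces and more generally for local complete intersections, by
Scheja--Storch \cite{SS72} and K\"allstr\"om \cite{Ka11}; and if the singular locus has codimension at
least three, by van Straten--Steenbrink \cite{SS85} and Flenner \cite{Fl88}. The log canonical case is
also known \cite{Dr14}, \cite{GK14}. Some hypothesis is needed: a singular normal surface with
free tangent sheaf is constructed in the recent preprint \cite{OA26}.

It is natural to replace local freeness by the existence of finite free resolutions.
Herzog \cite{He94} and Vasconcelos \cite{Va85} conjectured that nothing is gained in this way:
\begin{equation}\label{HV}
\pd T_X<\infty \quad\Longrightarrow\quad T_X \text{ is locally free.}
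\end{equation}
Wherever the Zariski--Lipman problem has a positive answer, this says that the tangent sheaf
has infinite projective dimension at every singular point. Much less is known here. Herzog
treated quasi-homogeneous complete intersections with an isolated singularity \cite{He94}.
Stanley--Reisner rings and affine semigroup rings were settled by Brumatti--Simis
\cite{BS95} and M\"uller--Patil \cite{MP99}. To our knowledge \eqref{HV} was open both for cones over
projective manifolds and for hypersurfaces.

We prove \eqref{HV}, with smoothness as the conclusion, for {\it every positively graded
algebra} (Theorem \ref{graded}) and for {\it every local complete intersection} (Theorem \ref{lci}).
There is no restriction on the dimension or on the singular locus. Thus either of the two main
hypotheses in Herzog's theorem suffices on its own, and the theorems of Hochster and K\"allstr\"om
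become the case of projective dimension zero. Flenner's theorem extends as well: a
variety with
$$\pd T_X\leq \codim \Sing X-3$$
is smooth (Theorem \ref{codim}). We do not prove \eqref{HV} for arbitrary varieties; the cases left open are
described at the end of the paper.

The difficulty is that a minimal generator of a non-free module cannot be detected by
pairing it with a $1$-form. If the projective dimension is finite, it can still be detected in
the derived category. Section 2 explains this and collects some reductions. In section 3 we apply
it to the Euler field. Section 4, which deals with complete intersections, is based on a different fact:
the length of a module of finite projective dimension is computed by its Atiyah class. In the last
section we use a resolution of singularities and the zeroes of vector fields on the exceptional divisor.

\section{Modules of finite projective dimension}

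All schemes are of finite type over $\bC$. For such a scheme $X$ we put
$T_X=(\Omega^1_X)^*$, so that the stalk of $T_X$ at a local ring $R$ of $X$ is $T_R=\Der_{\bC}(R)$. If $X$ is
normal of dimension $n$, then $\Omega^{[p]}_X=(\Omega^p_X)^{**}$ is the sheaf of $p$-forms which are regular on the
smooth locus, and $\omega_X=\Omega_X^{[n]}$.

\begin{definition}
The {\it projective dimension} $\pd\sM$ of a coherent sheaf $\sM$ is the supremum of the
projective dimensions of its stalks.
\end{definition}

\begin{conjecture}[Herzog, Vasconcelos]\label{conj}
If $\pd T_X<\infty$, then $T_X$ is locally free.
\end{conjecture}

The characteristic matters, even for graded hypersurfaces.

\begin{example}
Let $R=k[x,y,z,w]/(x^p+y^2+z^2+w^2)$, where $k$ has characteristic $p>2$. Then $\Der_k(R)$ is
the kernel of $(0,y,z,w)\colon R^4\to R$. Since $y,z,w$ is a regular sequence, this kernel has projective dimension one.
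\end{example}

We shall have to localize at non-closed points. Let $(R,\fm,\kappa)$ be a local ring of $X$ and
let $s_1,\dots,s_t\in R$ lift a transcendence basis of $\kappa$. Then
\begin{equation}\label{K}
K=\bC(s_1,\dots,s_t)\subset R,
\end{equation}
and $R$ is the local ring of a closed point on a scheme of finite type over $K$. The algebraic closure
$\overline K$ is isomorphic to $\bC$ as a field, so results on complex varieties apply after extension of scalars.

The following reduction is essentially contained in \cite{Li65}.

\begin{lemma}\label{normal}
If $\pd T_X<\infty$, then $X$ is normal and $\omega_X$ is invertible.
\end{lemma}

\begin{proof}
By Serre's criterion, normality follows if every local ring $R$ of depth at most one is regular.
Being a dual, $T_R$ has depth at least $\min(2,\depth R)$. So it is free by the Auslander--Buchsbaum formula.

Suppose $\depth R=0$ and choose a surjection $F\to\Omega^1_R$ with $F$ free. The cokernel of the injection
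$T_R\to F^*$ has finite projective dimension, hence is free. Therefore $\Omega^1_R\to T_R^*$ is onto and
$\Omega^1_R\simeq T_R^*\oplus N$ with $N^*=0$. Since $\kappa$ embeds in $R$, this forces $N=0$. Thus
$\Omega^1_R$ is free, and $R$ is regular because the characteristic is zero. In particular $X$ is reduced.
If $\depth R=1$, we may now use Lipman's theorem that a reduced local ring with free module of derivations
is normal \cite[Theorem 1]{Li65}; so $R$ is regular.

Finally, taking determinants in a finite free resolution of $T_X$ on a small open set shows that
$\omega_X$ is trivial on the smooth part of that set, hence on all of it.
\end{proof}

The next lemma is a standard property of perfect complexes. It replaces the fact that a minimal
generator of a free module spans a direct summand.

\begin{lemma}\label{detect}
Let $(R,\fm,\kappa)$ be a noetherian local ring, $T$ a finitely generated module of finite projective dimension, and
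$\delta\in T\setminus\fm T$, regarded as a map $R\to T$.
\begin{enumerate}
\item The induced maps $\Ext^i_R(\kappa,R)\to\Ext^i_R(\kappa,T)$ are injective.
\item The composition $\RHom_R(T,R)\xrightarrow{\ \delta\ }R\to\kappa$ is non-zero in the derived category of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_\bullet$ be the minimal free resolution of $T$. It is bounded, the differential of
$F_\bullet\otimes\kappa$ vanishes, and $\delta$ gives a non-zero vector $\bar\delta\in F_0\otimes\kappa$.
Let $I^\bullet$ be an injective resolution of $R$. Then $C=\Hom_R(\kappa,I^\bullet)$ is a complex of
$\kappa$-vector spaces, and
$$\RHom_R(\kappa,T)=C\otimes_RF_\bullet=C\otimes_\kappa(F_\bullet\otimes\kappa).$$
The map in (1) is induced by $c\mapsto c\otimes\bar\delta$, which is split injective. For (2), note that
morphisms $F_\bullet^*\to\kappa$ in the derived category are the elements of $F_0\otimes\kappa$, and that
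the given morphism is $\bar\delta$.
\end{proof}

\section{The Euler field}

In this section $R=\bigoplus_{j\geq0}R_j$ is a finitely generated graded algebra with $R_0=\bC$. It need not be
generated in degree one. We put $\fm=R_{>0}$ and denote by $\epsilon$ the Euler field, given by $\epsilon(f)=jf$ for $f\in R_j$.
Contraction with $\epsilon$ is written $i_\epsilon$. The exactness of the resulting complex of forms in
non-zero degrees is classical, see \cite{Na77}. We need to know that the extension class it defines does not vanish.

\begin{lemma}\label{class}
Suppose $R$ is normal of dimension $n\geq1$. Then there is a non-zero class
$\xi\in\Ext^n_R(\bC,\omega_R)$ which is mapped to zero by $i_\epsilon\colon\omega_R\to\Omega^{[n-1]}_R$.
\end{lemma}

\begin{proof}
The modules $\Omega^{[p]}_R$ are graded, and both $d$ and $i_\epsilon$ preserve degrees. For $p\geq1$ let
$W^p\subset\Omega^{[p]}_R$ be the sum of the pieces of positive degree. This is an $R$-submodule. On forms of degree $j$
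Cartan's formula reads $di_\epsilon+i_\epsilon d=j$. Hence contraction gives an exact sequence of $R$-modules
\begin{equation}\label{koszul}
0\to W^n\to W^{n-1}\to\dots\to W^1\to R\to\bC\to0.
\end{equation}
Let $\xi$ be the image in $\Ext^n_R(\bC,\omega_R)$ of its Yoneda class. A Yoneda class is killed by
the first map of the sequence defining it, so $i_\epsilon(\xi)=0$.

To see that $\xi\neq0$, choose a graded Noether normalization $A=\bC[x_1,\dots,x_n]\subset R$. For $A$ the sequence
\eqref{koszul} is the Koszul complex of the elements $(\deg x_i)x_i$, and its class $\xi_A$
generates $\Ext^n_A(\bC,\omega_A)\simeq\bC$. Pull-back of forms maps the sequence of $A$ to that of $R$ and is the
identity on $\bC$. Therefore the image of $\xi$ in $\Ext^n_A(\bC,\omega_R)$ equals the image of $\xi_A$ under
$\omega_A\to\omega_R$. The latter map is split injective over $A$: its composition with the trace
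$\omega_R\to\omega_A$ is multiplication by the rank of $R$ over $A$. Hence $\xi\neq0$.
\end{proof}

\begin{theorem}\label{graded}
Let $R$ be a finitely generated positively graded algebra with $R_0=\bC$. If $\Der_{\bC}(R)$ has finite projective dimension,
then $R$ is a polynomial ring.
\end{theorem}

\begin{proof}
By Lemma \ref{normal}, $R$ is a normal domain and $\omega_R$ is invertible. We may assume $n=\dim R\geq1$. Localize at $\fm$,
which does not change the groups $\Ext^n(\bC,-)$, and choose a generator of $\omega_R$. Contraction with this generator identifies $T_R$ with
$\Omega^{[n-1]}_R$, since both modules are reflexive. The map $i_\epsilon\colon\omega_R\to\Omega_R^{[n-1]}$ then becomes
$\epsilon\colon R\to T_R$. By Lemma \ref{class} it is not injective on $\Ext^n(\bC,-)$. So Lemma \ref{detect}(1) gives
$$\epsilon=\sum f_j\delta_j,\qquad f_j\in\fm,\quad\delta_j\in T_R.$$
Each $\delta_j$ induces a linear form $\lambda_j\colon\fm/\fm^2\to\bC$, and $\epsilon$ acts on $\fm/\fm^2$ by
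$x\mapsto\sum\lambda_j(x)f_j$. This action is invertible, its eigenvalues being positive integers. Hence the
$\lambda_j$ span the dual of $\fm/\fm^2$.

Let $x_1,\dots,x_e$ generate $\fm$ minimally. We have just seen that the matrix $(\delta_jx_i)$ has an $e\times e$ minor which is a unit.
Thus $e\leq\operatorname{rank}T_R=n$. A graded domain of dimension $n$ with $n$ generators is a polynomial ring.
\end{proof}

\begin{corollary}\label{conical}
Suppose that every completed local ring of $X$ at a closed point is the completion of a positively graded algebra at its
vertex. If $\pd T_X<\infty$, then $X$ is smooth.
\end{corollary}

\begin{proof}
The completion of $T_R$ is the module of continuous derivations of $\hat R$, and projective dimension does not change under
completion. Now apply Theorem \ref{graded}.
\end{proof}

This applies to toric varieties and, by Luna's slice theorem, to all good quotients of smooth varieties by reductive groups.

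\section{The Jacobian ideal}

Let $X$ be a normal local complete intersection of dimension $n$. If $X$ is locally given by a regular sequence
$f_1,\dots,f_e$ on a smooth variety, the {\it Jacobian ideal} $\sJ$ is generated by the $e\times e$ minors of the Jacobian matrix.
By the adjunction formula,
\begin{equation}\label{image}
\operatorname{im}(\Omega^n_X\to\omega_X)=\sJ\cdot\omega_X.
\end{equation}
It is a classical consequence of residue theory that $\sJ$ is not contained in an ideal generated by a system of parameters; compare
\cite{SS75}. We extend this to all modules of finite projective dimension. A related statement for test ideals in positive
characteristic appears in \cite{CHKV06}, and the idea of computing multiplicities by Atiyah classes goes back to
Ang\'eniol and Lejeune-Jalabert \cite{AL89}.

We recall the formalism from \cite{Il71}, \cite{BF03}. A bounded complex $\sE$ of vector bundles on any variety $Z$ has an Atiyah class
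$\at(\sE)\colon\sE\to\sE\otimes\Omega^1_Z[1]$. For every coherent sheaf $\sG$ there is a trace map
$$\tr\colon\Hom_{D(Z)}(\sE,\sE\otimes\sG[d])\to H^d(Z,\sG),$$
functorial in $\sG$. The classes $\tr(\at(\sE)^d)\in H^d(Z,\Omega^d_Z)$ commute with pull-back. On a projective manifold they
agree with $\ch_d(\sE)$ up to a non-zero constant.

\begin{theorem}\label{jacobian}
Let $X$ be a normal local complete intersection and $\sM\neq0$ a coherent sheaf of finite projective dimension.
Then $\sJ\cdot\sM\neq0$.
\end{theorem}

\begin{proof}
Suppose $\sJ\cdot\sM=0$. Let $R$ be the local ring at a generic point of the support of $\sM$ and choose $K$ as in \eqref{K}. The Jacobian
matrix of $R$ over $K$ is a submatrix of the one over $\bC$, so the Jacobian ideal over $K$ also kills $\sM$. After extending scalars
to $\overline K\simeq\bC$ and shrinking, we may therefore assume that $\sM$ is supported at one closed point $x$, and that $X$ is
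an open subset of a complete intersection in affine space. The point $x$ is singular, so $d=\dim X\geq2$.

Let $Z$ be a normal projective variety containing $X$ as an open subset, and $\pi\colon Y\to Z$ a desingularization. As a sheaf on $Z$, $\sM$ has a
bounded resolution $\sE\to\sM$ by vector bundles. The local Riemann--Roch formula \cite[Example 18.3.12]{Fu98} says that the length of $\sM$ is
the degree of the localized Chern character of $\sE$, applied to the Todd class $\tau_X(\sO_X)$. The virtual tangent bundle of $X$ is trivial, so
$\tau_X(\sO_X)=[X]$ by \cite[Corollary 18.3.1]{Fu98}. Hence
$$0<\operatorname{length}\sM=\deg\bigl(\ch_d(\sE)\cap[Z]\bigr)=\int_Y\ch_d(\pi^*\sE).$$
Thus the class $a=\tr(\at(\sE)^d)\in H^d(Z,\Omega^d_Z)$ has non-zero pull-back to $H^d(Y,\omega_Y)$.

The canonical map $\gamma\colon\Omega^d_Z\to\omega_Z$ factors as
$$\Omega^d_Z\to\pi_*\omega_Y\subset\omega_Z.$$
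Pull-back factors through $H^d(Z,\pi_*\omega_Y)$, so the image of $a$ in this group is non-zero. The quotient
$\omega_Z/\pi_*\omega_Y$ is supported in dimension at most $d-2$, whence $H^d(Z,\pi_*\omega_Y)=H^d(Z,\omega_Z)$. We conclude that
\begin{equation}\label{nonzero}
\gamma(a)\neq0.
\end{equation}

On the other hand, consider the maps of complexes
$$\sE\otimes\Omega^d_Z\xrightarrow{\ 1\otimes\gamma\ }\sE\otimes\omega_Z\longrightarrow\sM\otimes\omega_Z.$$
The second one is a quasi-isomorphism, because $\omega_Z$ is invertible near $x$ and $\sE$ is locally split exact elsewhere. The composition
vanishes by \eqref{image}, since $\sJ\cdot\sM=0$. So $1\otimes\gamma$ is zero in the derived category, and
$$\gamma(a)=\tr\bigl((1\otimes\gamma)[d]\circ\at(\sE)^d\bigr)=0.$$
This contradicts \eqref{nonzero}.
\end{proof}

\begin{theorem}\label{lci}
Let $X$ be a local complete intersection. If $\pd T_X<\infty$, then $X$ is smooth.
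\end{theorem}

\begin{proof}
By Lemma \ref{normal}, $X$ is normal. Working locally, we may assume that $X$ is cut out by a regular sequence of length $e$ in an open subset of
$\bC^N$. The Jacobian matrix gives an exact sequence
$$0\to T_X\to\sO_X^N\to\sO_X^e\to\sM\to0.$$
Then $\sM$ has finite projective dimension. By Cramer's rule it is killed by the $e\times e$ minors, that is, by $\sJ$. Theorem \ref{jacobian} yields
$\sM=0$, so the Jacobian matrix has rank $e$ everywhere.
\end{proof}

\begin{corollary}
Let $X$ be a threefold with terminal singularities. If $\pd T_X<\infty$, then $X$ is smooth.
\end{corollary}

\begin{proof}
By Lemma \ref{normal}, $K_X$ is Cartier, and terminal threefold singularities of index one are hypersurface singularities \cite{Re83}.
\end{proof}

\section{The singular locus}

We now drop all assumptions on the structure of $X$. The proofs in \cite{SS85} and \cite{Fl88} extend the dual basis of a basis of $T_X$ to a resolution
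and pair it there with the lifted vector fields. We follow this strategy, with the complex $\RHom(T_X,\sO_X)$ in place of the dual basis.

Let $X$ be normal and let $(R,\fm,\kappa)$ be its local ring at a generic point of $\Sing X$. Put $c=\dim R\geq2$, let $U$ be the punctured spectrum,
which is regular, and choose $K=\bC(s_1,\dots,s_t)$ as in \eqref{K}. Localizing a functorial resolution of $X$, we get a sequence of blow-ups
$\pi\colon Y\to\Spec R$ which is an isomorphism over $U$ and whose reduced closed fiber $E=\sum E_i$ is a simple normal crossing divisor. There is a
divisor $A$ supported on $E$ with $-A$ ample. Set
$$\sW=\Omega^1_{Y/\bC}(\log E).$$
Every $\delta\in T_R$ lifts to a logarithmic vector field, i.e., to a map $\delta\colon\sW\to\sO_Y$; see \cite[Corollary 4.7]{GKK10}.

\begin{lemma}\label{extend}
For $\sG=\sO_Y$ and $\sG=\sW$, restriction $H^i(Y,\sG)\to H^i(U,\sG)$ is bijective for $i\leq c-3$.
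\end{lemma}

\begin{proof}
It suffices to show $H^i_E(Y,\sG)=0$ for $i\leq c-2$. In view of the sequence
$$0\to\sO_Y^t\to\sW\to\Omega^1_{Y/K}(\log E)\to0,$$
we may replace $\sW$ by $\Omega^1_{Y/K}(\log E)$. By formal duality the two local cohomology groups are dual to
$$R^{c-i}\pi_*\omega_{Y/K}\qquad\text{and}\qquad R^{c-i}\pi_*\bigl(\Omega^{c-1}_{Y/K}(\log E)(-E)\bigr).$$
The first vanishes by Grauert--Riemenschneider. The second vanishes by Steenbrink's theorem \cite{St85}, which states that
$R^q\pi_*(\Omega^p_{Y/K}(\log E)(-E))=0$ for $p+q>c$.
\end{proof}

\begin{lemma}\label{pairing}
Let $\delta\in T_R$ satisfy $\delta(s_j)\in\fm$ for all $j$. Then the map
$\delta\colon H^0(E,\sW|_E)\to H^0(E,\sO_E)$ vanishes.
\end{lemma}

\begin{proof}
By hypothesis $\delta|_E$ factors through $\Omega^1_{Y/K}(\log E)|_E$. Let $\eta$ be a section of this bundle. We extend scalars to
$\overline K\simeq\bC$, so that the $E_i$ become projective manifolds. The residue of $\eta$ along $E_i$ is a constant $r_i$. Consider the residue sequence
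$$0\to\Omega^1_{E_i}\to\Omega^1_{Y/K}(\log E)|_{E_i}\to\sO_{E_i}\oplus\bigoplus_{j\neq i}\sO_{E_i\cap E_j}\to0.$$
Up to a constant factor, its connecting map sends $(r_j)_j$ to $\sum_jr_jc_1(E_j)|_{E_i}\in H^1(E_i,\Omega^1_{E_i})$. So this class vanishes for every $i$.
The real and imaginary parts of $\sum r_jE_j$ are therefore exceptional and numerically trivial over the base. By the negativity lemma all
$r_j$ vanish. Thus $\eta|_{E_i}$ is a holomorphic $1$-form on $E_i$, and $\delta(\eta)|_{E_i}$ is its contraction with the vector field $\delta_i$
which $\delta$ induces on $E_i$.

Being logarithmic, $\delta$ preserves $\sO_Y(-A)$ and $\sO_Y(-A-E_i)$. Since $\delta(K)\subset\fm$, its action on the quotient is $K$-linear. Hence
$\delta_i$ lifts to the ample line bundle $\sO_{E_i}(-A)$. In a suitable projective embedding $\delta_i$ is then induced by a linear vector field, and it has a zero by
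Borel's fixed point theorem. The function $\delta(\eta)|_{E_i}$ is constant and vanishes at this point.
\end{proof}

\begin{theorem}\label{codim}
Suppose $\pd T_X<\infty$. Let $R$ be the local ring at the generic point of a component of $\Sing X$ of codimension $c$. Then
$\pd T_R=c-2$, and $R$ is Gorenstein.
\end{theorem}

\begin{proof}
By Lemma \ref{normal}, $X$ is normal, so we can use the notation above. Put $h=\pd T_R$. Since $\depth T_R\geq2$, we have
\begin{equation}\label{AB}
h+2\leq\depth R\leq c.
\end{equation}
If $h=c-2$, then $R$ is Cohen--Macaulay, and it is Gorenstein because $\omega_X$ is invertible. So assume $h\leq c-3$.

Let $F_\bullet$ be the minimal free resolution of $T_R$. The dual complex $F^*=\RHom(T_R,R)$ consists of free modules in degrees $0,\dots,h$, and on $U$ it is
quasi-isomorphic to $\sW|_U$. By \eqref{AB}, the local cohomology of $F^*$ and of $R$ at $\fm$ vanishes in degrees at most $h+1$. Together with
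Lemma \ref{extend}, this gives isomorphisms
\begin{align*}
F^*&\simeq\tau_{\leq h}R\Gamma(U,\sW)\simeq\tau_{\leq h}R\Gamma(Y,\sW),\\
R&\simeq\tau_{\leq h}R\Gamma(U,\sO_U)\simeq\tau_{\leq h}R\Gamma(Y,\sO_Y)
\end{align*}
in the derived category of $R$. They are compatible with contraction by any $\delta\in T_R$. Restricting to $E$, we obtain a commutative square
$$\begin{array}{ccc}
F^*&\longrightarrow&R\Gamma(E,\sW|_E)\\[2pt]
{\scriptstyle\delta}\big\downarrow&&\big\downarrow{\scriptstyle\delta}\\[2pt]
R&\longrightarrow&R\Gamma(E,\sO_E).
\end{array}$$
Since $E$ is a scheme over $\kappa$, the right column is a morphism of complexes of $\kappa$-vector spaces. Choose a $\kappa$-linear morphism
$\rho\colon R\Gamma(E,\sO_E)\to\kappa$ with $\rho(1)=1$. The bottom row followed by $\rho$ is the residue map $R\to\kappa$.

Now suppose $\delta(s_j)\in\fm$ for all $j$. A morphism from a complex of vector spaces to $\kappa$ is determined by its effect on $H^0$. So by Lemma
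\ref{pairing} the right column followed by $\rho$ is zero. Hence $F^*\to R\to\kappa$ is zero, and Lemma \ref{detect}(2) gives $\delta\in\fm T_R$.
In other words, the map
$$T_R/\fm T_R\to\kappa^t,\qquad\delta\mapsto(\delta s_1,\dots,\delta s_t),$$
is injective. Then $T_R$ is generated by $t$ elements. But it has rank $t+c$, a contradiction.
\end{proof}

\begin{corollary}
Suppose $\pd T_X<\infty$. Then $X$ is smooth under each of the following conditions.
\begin{enumerate}
\item $\pd T_X\leq\codim\Sing X-3$.
\item Locally, $X$ has codimension at most two in a smooth variety or is an almost complete intersection.
\item $X$ has pure dimension at least three, and its singularities are isolated and infinitesimally rigid.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume $X$ singular and take $R$ as in Theorem \ref{codim}. This theorem contradicts (1). In case (2), the Gorenstein ring $R$ is a complete intersection, by Serre's theorem in
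codimension two and by Kunz's theorem \cite{Ku74} for almost complete intersections. Theorem \ref{lci}, applied to a neighborhood of the point, gives a contradiction. In case (3) we have
$\depth R=c\geq3$ and $\depth T_R=2$. By Schlessinger \cite{Sc71}, the space of first order deformations of an isolated singularity of depth at least three is
$H^1(U,T_U)=H^2_{\fm}(T_R)$, and this space is non-zero.
\end{proof}

The number $3$ in (1) cannot be replaced by $2$, in view of the surface of \cite{OA26}.

We finally come back to Conjecture \ref{conj}. A counterexample $X$ would have to be normal with $K_X$ Cartier. At none of its singular points could it be a complete
intersection or quasi-homogeneous. At the generic point of each component of $\Sing X$, of codimension $c$ say, it would be Gorenstein with $\pd T_X=c-2$.
For $c=2$ these are the properties of a counterexample to the Zariski--Lipman problem. We do not know whether such examples have analogues with $c\geq3$.

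\begin{problem}
Is there an isolated Gorenstein singularity of dimension $n\geq3$ whose tangent sheaf has projective dimension $n-2$? Can it be log canonical?
\end{problem}

\end{document}
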